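\documentclass[12pt]{amsart}
\usepackage{enumerate,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Sq}{Sq}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ft}{\mathbb{F}_2}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\iz}{\mathfrak{i}_0}
\newcommand{\iu}{\mathfrak{i}_1}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ba}[1]{\overline{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\begin{abstract}
We determine the possible values of the first isotropy index of an anisotropic quadratic form of given type $(r,s)$ in characteristic two. We also prove the conjecture of Scully and Zhu that Vishik's excellent connections persist for singular quadrics. Both results follow from a congruence modulo four between bidegrees of correspondences. It holds in any characteristic, for arbitrary projective varieties without points of odd degree.
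\end{abstract}
\title{On excellent connections and the first isotropy index of degenerate quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Several of the deepest results on quadratic forms were for a long time confined to characteristic not two, for lack of Steenrod operations. Haution \cite{Hau} constructed a weak form of the first operation over any field, and deduced a parity property of the first Witt index. All the operations are now available on smooth varieties (\cite{Pri,AE}). Degenerate forms remain a difficulty. In characteristic two an anisotropic form is an orthogonal sum
\[
[a_1,b_1]\perp\cdots\perp[a_r,b_r]\perp\langle c_1,\dots,c_s\rangle,
\]
and its quadric is not smooth when $s\geq 2$. The pair $(r,s)$ is called the type of the form.

Hoffmann's conjecture says that the first isotropy index $i$ of an anisotropic form of dimension $n$ is at most the largest power of two dividing $n-i$. It was proved by Karpenko in characteristic not two \cite{Kar03}. In characteristic two it is due to Scully for $r=0$ \cite{Scu}, to Primozic for $s\leq 1$ \cite{Pri}, and to Karpenko in the remaining cases \cite{Kar22}. Scully and Zhu \cite{SZ} showed that the type imposes further restrictions on $i$. They raised the problem of finding these restrictions and obtained partial results. They also conjectured that Vishik's theorem on excellent connections \cite{Vis} extends to degenerate forms with $r\geq1$, and verified this for $n\leq 9$.\\

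In this article we prove their conjecture (Theorem~\ref{th:excellent}) and solve their problem (Theorem~\ref{th:values}). The answer is the following. Let $r\geq 1$ and $n=2r+s$. An integer $i\geq1$ is the first isotropy index of some anisotropic form of type $(r,s)$ if and only if there is a power $2^v\geq i$ such that
\[
n\equiv i \pmod{2^v}\qquad\text{and}\qquad r\not\equiv 1,2,\dots,i-1\pmod{2^v}.
\]

Both results come from a statement which involves no quadratic form (Theorem~\ref{th:congruence}). Let $X\subset\PP^{n-1}$ and $Y\subset\PP^{m-1}$ be closed subschemes, with arbitrary singularities, having no point of odd degree. The class in $\PP^{n-1}\times\PP^{m-1}$ of a cycle on $X\times Y$ has the form $\sum d_{a,b}\,h_1^ah_2^b$. We prove that
\[
d_{a,\,b+2^l-1}\equiv d_{a+2^l-1,\,b}\pmod 4
\]
whenever $2a<n$, $2b<m$, and each of the intervals $[a,n-a]$ and $[b,m-b]$ contains a positive integer of $2$-adic valuation $l$.

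The idea of combining Steenrod operations with degrees modulo four comes from Rost's degree formula (see \cite{Mer}), and underlies \cite{Vis}. We apply the operations to the complement of $X\times Y$, which is always smooth, and to classes lying just off the Chow groups in its motivic cohomology. Steenrod operations on the complement of a quadric were used by Dugger and Isaksen \cite{DI} to study sums-of-squares formulas. The use of Milnor's operations in connection with anisotropy goes back to Voevodsky. In characteristic two we rely on the operations constructed in the preprint \cite{AE} of Annala and Elmanto.

Our results on isotropy indices concern the extensions over which the quasilinear part stays anisotropic. We do not determine the full splitting pattern of a degenerate form.

\section{Notations}
We fix a field $F$. A \emph{variety} is a separated $F$-scheme of finite type, possibly reducible or non-reduced. We write $\CH$ for the Chow group and $\Ch=\CH/2$. A projective variety is \emph{anisotropic} if each of its closed points has even degree.\\

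\paragraph{\bf Bidegrees} Let $X\subset\PP^{n-1}$ and $Y\subset\PP^{m-1}$ be closed subvarieties, and $\alpha\in\CH(X\times Y)$. We write the image of $\alpha$ in
\[
\CH(\PP^{n-1}\times\PP^{m-1})=\Z[h_1,h_2]/(h_1^n,h_2^m)
\]
as $\sum d_{a,b}(\alpha)h_1^ah_2^b$, with $d_{a,b}(\alpha)=0$ unless $0\leq a<n$ and $0\leq b<m$. These integers do not change under field extensions. Each of them is the degree of a zero-cycle on $X\times Y$, hence is even if $X$ or $Y$ is anisotropic. The transpose of $\alpha$ is denoted by $\alpha^\top$.\\

\paragraph{\bf Motivic cohomology} For a smooth variety $V$ we write $H^{p,q}(V)$ for motivic cohomology with coefficients in $\Z/2$ (see \cite{MVW}). We have $H^{2c,c}(V)=\Ch^c(V)$, and $H^{p,q}(V)=0$ for $p>2q$. The group $H^{2c-1,c}(V)$ vanishes for $c\leq 0$. By the coefficient sequence, the integral Bockstein maps it onto the subgroup of $\CH^c(V)$ killed by two.\\

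\paragraph{\bf Quadratic forms} In this paragraph $F$ has characteristic two. We write $[a,b]$ for the form $ax^2+xy+by^2$, $\langle c\rangle$ for $cx^2$, and $\HH=[0,0]$. A form of type $(r,s)$ has dimension $2r+s$. Its \emph{quasilinear part} is its restriction to the radical of the polar form, and has dimension $s$. Any form $q$ is isometric to $w\HH\perp e\langle0\rangle\perp q_{\an}$ with $q_{\an}$ anisotropic. The integer $w$ is the \emph{Witt index}, and $\iz(q)=w+e$ is the maximal dimension of a totally isotropic subspace. The form is \emph{nondefective} if $e=0$. For $q$ anisotropic of dimension at least two, $F(q)$ is the function field of its projective quadric, and $\iu(q)=\iz(q_{F(q)})$ is the \emph{first isotropy index}.

We shall use the following facts, all of which are recalled in \cite[\S2]{SZ}. Here $q$ is anisotropic, of type $(r,s)$ and of dimension $n\geq2$.
\begin{enumerate}[(Q1)]
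\item The quadric of $q$ is anisotropic (Springer's theorem). The form $q$ stays anisotropic over purely transcendental extensions, and nondefective over separable extensions.
\item If $r\geq1$, then $F(q)/F$ is separable. If $n\geq 3$ and $q_E$ has positive Witt index, then $E(q)/E$ is purely transcendental.
\item If $q_E$ is isotropic, then $\iz(q_E)\geq\iu(q)$.
\item The integer $\iu(q)$ is at most the largest power of two dividing $n-\iu(q)$ (\cite{Scu,Pri,Kar22}).
\item An anisotropic form of dimension at most $n-\iu(q)$ stays anisotropic over $F(q)$ (\cite{KM}, \cite[Theorem~5.2]{Tot}).
\end{enumerate}

\section{Steenrod squares next to the Chow groups}
In this section and the next one, the characteristic of $F$ is arbitrary. The following theorem is proved in \cite{Voe} and \cite[\S5.1]{HKO} in characteristic not two, and in \cite[Theorem~1.1]{AE} in characteristic two.

\begin{theorem}
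\label{th:steenrod}
On smooth varieties there are natural additive operations
\[
\Sq^{2j}\colon H^{p,q}\to H^{p+2j,q+j},\qquad \Sq^{2j+1}=\Sq^1\circ\Sq^{2j}\colon H^{p,q}\to H^{p+2j+1,q+j},
\]
where $\Sq^0$ is the identity and $\Sq^1$ is the Bockstein, with the following properties.
\begin{enumerate}[(a)]
\item \label{adem} The Adem relations have their classical form, except for the coefficients of the terms $\Sq^a\Sq^b$ with $a$ and $b$ both odd. These coefficients are elements of $H^{*,*}(\Spec F)$.
\item \label{cartan} The Cartan formula has its classical form, with the same exception for the terms $\Sq^a(x)\Sq^b(y)$ with $a$ and $b$ both odd.
\item \label{unstable} If $x\in H^{2c,c}$, then $\Sq^{2c}x=x^2$. If $x\in H^{p,q}$, $j>p-q$ and $j\geq q$, then $\Sq^{2j}x=0$.
\end{enumerate}
\end{theorem}

For a smooth variety $V$ we set
\[
\Hc(V)=\bigoplus_c\big(H^{2c-1,c}(V)\oplus\Ch^c(V)\big).
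\]
The odd squares send the first summands to $\Ch(V)$, and they vanish on $\Ch(V)$.

\begin{lemma}
\label{lemm:milnor}
There are natural additive operations
\[
Q_l\colon H^{2c-1,c}(V)\to\Ch^{c+2^l-1}(V),\qquad l\geq0,
\]
with $Q_0=\Sq^1$, such that for $y\in H^{2c-1,c}(V)$ and $z\in\Ch(V)$ we have $Q_l(yz)=Q_l(y)z$ and
\begin{equation}
\label{eq:milnor}
\Sq^{2j+1}y=\sum_{2^l\leq j+1}\Sq^{2(j+1-2^l)}Q_l\,y.
\end{equation}
\end{lemma}
\begin{proof}
The squares preserve $\Hc(V)$, and a composite of two odd squares vanishes on it. By Theorem~\ref{th:steenrod}, \eqref{adem}, the classical Adem relations therefore hold on $\Hc(V)$. Thus $\Hc(V)$ is a module over the topological Steenrod algebra. By \eqref{cartan}, the product $\Hc(V)\otimes\Ch(V)\to\Hc(V)$ satisfies the classical Cartan formula.

Let $Q_l$ be Milnor's primitive element of degree $2^{l+1}-1$ \cite{Mil}. Having odd degree, it kills $\Ch(V)$. Being primitive, it then satisfies $Q_l(yz)=Q_l(y)z$. Milnor's product formula gives
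\[
Q_l\Sq^{p}=\Sq^{p}Q_l+Q_{l+1}\Sq^{p-2^{l+1}},
\]
where squares of negative degree are zero. Applying this repeatedly, starting from $\Sq^{2j+1}=Q_0\Sq^{2j}$, we obtain \eqref{eq:milnor}.
\end{proof}

\section{A congruence between bidegrees}
Let $l\geq1$. We say that an integer $a$ is \emph{$l$-admissible for $n$} if $2a<n$ and there is a positive integer $M$ of $2$-adic valuation $l$ with $a\leq M\leq n-a$. We allow $a\leq0$. If $a$ is $l$-admissible for $n$, then so is every smaller integer.

Let $X\subset\PP^{n-1}$ be an anisotropic closed subvariety, and $U$ its complement. Every cycle on $X$ has even degree, so the localization sequence gives
\[
\Ch(U)=\Ft[h]/(h^n),
\]
where $h$ is the hyperplane class.

\begin{proposition}
\label{prop:one}
If $c$ is $l$-admissible for $n$, then every $y\in H^{2c-1,c}(U)$ satisfies
\[
Q_l\,y=h^{2^l-1}\,Q_0\,y.
\]
\end{proposition}
\begin{proof}
We may assume that $c\geq1$, since otherwise $y=0$. Let $M$ be as in the definition. For each $p\geq0$ with $2^p\leq n-c$, write
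\[
Q_p\,y=\varepsilon_p\,h^{c+2^p-1},\qquad \varepsilon_p\in\Ft.
\]
We have $2^l\leq M\leq n-c$, and we must show that $\varepsilon_l=\varepsilon_0$. Consider in $\Ft[x]$ the polynomials
\[
g=\sum_p\varepsilon_p\,(x^{2^p}+x^{2^{p+1}}),\qquad f=(1+x)^{c-1}g=\sum_p\varepsilon_p\,x^{2^p}(1+x)^{c+2^p-1}.
\]
By Theorem~\ref{th:steenrod} we have $\Sq^{2j}(h^e)=\binom ej h^{e+j}$. So \eqref{eq:milnor} shows that, for $j\leq n-1-c$, the class $\Sq^{2j+1}y$ equals $h^{c+j}$ times the coefficient of $x^{j+1}$ in $f$. By Theorem~\ref{th:steenrod}, \eqref{unstable}, we have $\Sq^{2j}y=0$ for $j\geq c$, hence also $\Sq^{2j+1}y=0$. Therefore $f$ has no term in the degrees $c+1,\dots,n-c$.

Put $w=\max(M-2,c-1)$. Then $w$ is $M-2$ or $M-1$, and $w+2\leq n-c$. The coefficient of $x^{w+2}$ in
\[
(1+x)^wg=(1+x)^{w-c+1}f
\]
involves only the terms of $f$ of degrees $c+1,\dots,w+2$. It is therefore zero.

Let $\theta_p$ be the coefficient of $x^{w+2}$ in $(1+x)^wx^{2^p}$. We have $\theta_0=0$, and $\theta_p=\binom{w}{2^p-2}$ for $p\geq1$. The binary digits of $w$ in the positions $1,\dots,l-1$ are equal to one, and its digit in position $l$ is zero. By Lucas's theorem, $\theta_p=1$ exactly when $1\leq p\leq l$. Hence
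\[
0=\sum_p\varepsilon_p(\theta_p+\theta_{p+1})=\varepsilon_0+\varepsilon_l.\qedhere
\]
\end{proof}

\begin{theorem}
\label{th:congruence}
Let $X\subset\PP^{n-1}$ and $Y\subset\PP^{m-1}$ be anisotropic closed subvarieties over an arbitrary field. Let $l\geq1$ and $D=2^l-1$. Assume that $a$ is $l$-admissible for $n$, and that $b$ is $l$-admissible for $m$. Then for every $\alpha\in\CH(X\times Y)$ we have
\[
d_{a,\,b+D}(\alpha)\equiv d_{a+D,\,b}(\alpha)\pmod4.
\]
\end{theorem}
\begin{proof}
We may assume that $\alpha$ has pure codimension $c=a+b+D$ in $\PP^{n-1}\times\PP^{m-1}$. Let $W$ be the complement of $X\times Y$ in this product. It contains $U\times\PP^{m-1}$, where $U=\PP^{n-1}\setminus X$. By the localization sequence, the restrictions
\[
\Ft[h_1,h_2]/(h_1^n,h_2^m)\to\Ch(W)\to\Ch(U\times\PP^{m-1})
\]
are bijective.

The image of $\alpha$ in $\CH^c(\PP^{n-1}\times\PP^{m-1})$ is $2\nu$ for some class $\nu$. The restriction of $\nu$ to $W$ is killed by two. So there is $y\in H^{2c-1,c}(W)$ such that $Q_0\,y$ is the reduction of $\nu$ modulo two. Let $\eta\in\Ft$ be the coefficient of $h_1^{a+D}h_2^{b+D}$ in $Q_l\,y$, taken to be zero if an exponent is out of range. We claim that
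\begin{equation}
\label{eq:eta}
\eta=\tfrac12\,d_{a,\,b+D}(\alpha)\bmod 2.
\end{equation}

Both sides vanish unless $0\leq b+D<m$, which we now assume. By the projective bundle theorem, the restriction of $y$ to $U\times\PP^{m-1}$ can be written
\[
\sum_{j=0}^{m-1}y_j\,h_2^j,\qquad y_j\in H^{2(c-j)-1,\,c-j}(U).
\]
By Lemma~\ref{lemm:milnor}, its image under $Q_p$ is $\sum_jQ_p(y_j)h_2^j$ for every $p$. The class $y_{b+D}$ lies in $H^{2a-1,a}(U)$. If $a\leq0$ it is zero, and so are both sides of \eqref{eq:eta}. If $a\geq1$, then
\[
Q_0\,y_{b+D}=\tfrac12\,d_{a,\,b+D}(\alpha)\,h_1^a,\qquad Q_l\,y_{b+D}=\eta\,h_1^{a+D},
\]
and $a+D<n$ by admissibility. Thus \eqref{eq:eta} follows from Proposition~\ref{prop:one}.

Exchanging the two factors, and keeping the same class $y$, we find that $\eta$ is also equal to $\tfrac12 d_{a+D,\,b}(\alpha)$ modulo two.
\end{proof}

\begin{remark}
The strict inequality in the definition of admissibility is needed. A real curve of genus one without real points has embeddings into $\PP^3$ of degrees four and six. Its diagonal violates the congruence for $n=m=4$, $a=b=2$ and $l=1$.
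\end{remark}

\section{Excellent connections}
From now on $F$ has characteristic two. The next lemma is the part of Rost's decomposition of an isotropic quadric which requires no smoothness.

\begin{lemma}
\label{lemm:plane}
Let $q=\HH\perp q'$ be a form of dimension $n\geq3$, with $q'$ not identically zero. Let $X\subset\PP^{n-1}$ and $X'\subset\PP^{n-3}$ be the quadrics of $q$ and $q'$. Let $T$ be a closed subvariety of a projective space, and $\alpha\in\CH(X\times T)$. Then there are $\alpha'\in\CH(X'\times T)$ and $\gamma\in\CH(T)$ such that, for all $b$,
\[
d_{a,b}(\alpha)=d_{a-1,b}(\alpha')\quad(2\leq a\leq n-2),\qquad d_{1,b}(\alpha)=2\,d_b(\gamma).
\]
Here $d_b(\gamma)$ is the degree of the component of $\gamma$ of codimension $b$ in the ambient space.
\end{lemma}
\begin{proof}
Write $q=z_0z_1+q'$. The quadric $X$ is integral, and its open subset $z_0\neq0$ is an affine space. The section $z_0=0$ is a cone over $X'$, whose vertex is a rational point $x$. The complement of $x$ in this cone is a line bundle over $X'$. By localization and homotopy invariance, we can write
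\begin{equation}
\label{eq:cone}
\alpha=[X]\times\gamma+C(\alpha')+[x]\times\gamma',
\end{equation}
where $C(\alpha')$ is the closure of the pull-back of a cycle $\alpha'$ on $X'\times T$.

The first term of \eqref{eq:cone} contributes only to $d_{1,b}$, by $2d_b(\gamma)$. The third contributes only to $d_{n-1,b}$. In the hyperplane $z_0=0$ with $x$ removed, $C(\alpha')$ is the pull-back of $\alpha'$ along the projection to $\PP^{n-3}$. Hence $d_{a,b}(C(\alpha'))=d_{a-1,b}(\alpha')$ for $a\leq n-2$. This number is zero for $a=1$, because $X'\neq\PP^{n-3}$.
\end{proof}

Let $q$ be an anisotropic form of type $(r,s)$ with $r,s\geq1$. Let $n=2r+s$, and let $X$ be the quadric of $q$. Over an algebraic closure $q$ becomes $r\HH\perp\langle1\rangle\perp(s-1)\langle0\rangle$. On the corresponding quadric $\ba X$ we have the classes $h^u$ of linear sections of codimension $u<r$, which have degree two. We also have the classes $l_j$ of linear subspaces of dimension $j\leq r+s-2$, which have degree one. This gives exactly one class in each dimension. Repeated use of \eqref{eq:cone} shows that their external products generate $\CH(\ba X\times\ba X)$. The bidegrees show that these products form a basis.

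Let $\alpha\in\CH_{n-2}(X\times X)$. Its coefficients on the products $l_j\times l_{j'}$ are bidegrees, hence are even. So its image in $\Ch(\ba X\times\ba X)$ is
\begin{equation}
\label{eq:coefficients}
\ba\alpha=\sum_{u=0}^{r-1}\Big(\tfrac12\,d_{u+1,\,n-1-u}(\alpha)\;h^u\times l_u+\tfrac12\,d_{n-1-u,\,u+1}(\alpha)\;l_u\times h^u\Big).
\end{equation}

We recall the combinatorics of excellent forms. Put $n_0=n$. As long as $n_t\geq2$, define $k_t$ by $2^{k_t}<n_t\leq2^{k_t+1}$, and put $n_{t+1}=2^{k_t+1}-n_t$. Let $j_t=(n-n_t)/2$. A pair of integers $(u,u')$ is \emph{excellent} if, for some $t$,
\[
j_t\leq u,u'<j_{t+1}\qquad\text{and}\qquad u+u'=j_t+j_{t+1}-1.
\]
The next statement is the degenerate version of Vishik's theorem, conjectured in \cite{SZ}.

\begin{theorem}
\label{th:excellent}
Let $X$ be the quadric of an anisotropic form of type $(r,s)$, with $r,s\geq1$. Let $(u,u')$ be an excellent pair for $n=2r+s$, with $u,u'<r$. Then for every $\alpha\in\CH_{n-2}(X\times X)$, the cycle $\ba\alpha$ contains $h^u\times l_u$ if and only if it contains $l_{u'}\times h^{u'}$.
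\end{theorem}
\begin{proof}
Let $t$ be as in the definition. Put $l=k_t$, $D=2^l-1$, $a=u+1$ and $b=u'+1$. We have $n_t\geq n-2u\geq s+2\geq 3$, so that $l\geq1$. Since $j_t+j_{t+1}=n-2^l$, we have $a+b+D=n$. By \eqref{eq:coefficients}, the two coefficients to be compared are $\tfrac12d_{a,b+D}(\alpha)$ and $\tfrac12d_{a+D,b}(\alpha)$.

The sequence $(k_p)$ is strictly decreasing. Therefore
\[
M=\sum_{p=0}^t(-1)^p2^{k_p}=\frac{n+(-1)^tn_{t+1}}2
\]
is a positive integer of $2$-adic valuation $l$. It is an endpoint of the interval $[j_{t+1},n-j_{t+1}]$. Moreover $a$ and $b$ are at most $j_{t+1}$, and at most $r<n/2$. So both are $l$-admissible for $n$, and Theorem~\ref{th:congruence} applies.
\end{proof}

\begin{remark}
The bidegrees $d_{a,b}(\alpha)$ with $a,b>r$ leave no trace in $\ba\alpha$, but Theorem~\ref{th:congruence} still controls them. It applies even when $r=0$, where the quadric has no smooth point. This case is used below.
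\end{remark}

\section{Values of the first isotropy index}
In the first three statements of this section we fix an integer $i\geq2$ and a power $2^v\geq i$.

Let $X\subset\PP^{N-1}$ be the quadric of a nonzero form, and $\alpha\in\CH(X\times X)$. For an integer $c\geq1$ with $c\equiv N-i\pmod2$, we set
\[
m_c(\alpha)=d_{a,b}(\alpha),\qquad\text{where}\quad a=\frac{N-i-c}2+1,\quad b=\frac{N-i+c}2.
\]
If $c>N-i$, then $a\leq0$ and $m_c(\alpha)=0$.

To a positive odd multiple $c_0$ of $2^v$ we attach a \emph{chain} $c_0>c_1>\dots>c_z=2^v$. If $c_t\neq2^v$, we define $k_t$ by $2^{k_t}<c_t<2^{k_t+1}$, and we put $c_{t+1}=2^{k_t+1}-c_t$. All the $c_t$ are odd multiples of $2^v$, and $k_0>k_1>\dots>k_{z-1}>v$.

\begin{lemma}
\label{lemm:chain}
Let $X\subset\PP^{N-1}$ be an anisotropic quadric. Assume that $N=c_0+\delta$, with $|\delta|\leq i$ and $\delta\equiv i\pmod2$. If $t<z$ and $(-1)^t\delta\neq-i$, then every $\alpha\in\CH(X\times X)$ satisfies
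\[
m_{c_t}(\alpha)\equiv m_{c_{t+1}}(\alpha^\top)\pmod4.
\]
\end{lemma}
\begin{proof}
Put $l=k_t$, $D=2^l-1$, $\epsilon=(-1)^t$ and
\[
a=\frac{N-i-c_t}2+1,\qquad b=\frac{N-i-c_{t+1}}2+1.
\]
The two sides of the congruence are $d_{a,b+D}(\alpha)$ and $d_{a+D,b}(\alpha)$. Since $a\leq b$, it suffices by Theorem~\ref{th:congruence} to check that $b$ is $l$-admissible for $N$.

We have $N-2b=c_{t+1}+i-2>0$. The positive integer
\[
M=\sum_{p=0}^t(-1)^p2^{k_p}=\frac{c_0+\epsilon c_{t+1}}2
\]
has $2$-adic valuation $l$. Our assumptions give $2-i\leq\epsilon\delta\leq i$, so that
\[
|2M-N|=|c_{t+1}-\epsilon\delta|\leq c_{t+1}+i-2=N-2b.
\]
This means that $b\leq M\leq N-b$.
\end{proof}

In the next two lemmas, $q$ is an anisotropic form of dimension $n$ with quadric $X$, and $\alpha\in\CH(X\times X)$. We consider an extension $E/F$ such that $q_E$ is nondefective, and write
\[
q_E\simeq w\HH\perp q',
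\]
with $q'$ anisotropic of dimension $N=n-2w$. The quadric of $q'$ is denoted by $X'$.

\begin{lemma}
\label{lemm:reduction}
If $N>i$, there is $\alpha'\in\CH(X'\times X')$ such that $m_c(\alpha')=m_c(\alpha)$ and $m_c(\alpha'^\top)=m_c(\alpha^\top)$ for all $c\leq N-i$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lemm:plane} to $\alpha_E$, $w$ times in each factor. We obtain a cycle $\alpha'$ with $d_{a,b}(\alpha')=d_{a+w,b+w}(\alpha)$ for $1\leq a,b\leq N-1$. When $c\leq N-i$, the two indices defining $m_c(\alpha')$ lie in this range.
\end{proof}

\begin{lemma}
\label{lemm:gap}
If $m_c(\alpha)\equiv2\pmod4$, then $|N-c|\geq i$.
\end{lemma}
\begin{proof}
Put $u=(n-i-c)/2$ and $b=(n-i+c)/2$. Then $m_c(\alpha)=d_{u+1,b}(\alpha)$, and $u\geq0$ because this number is nonzero. If $w\leq u$, then $N\geq c+i$.

Assume that $w>u$. Since $n-2u=c+i\geq3$, we can apply Lemma~\ref{lemm:plane} $u+1$ times in the first factor. The last application yields a cycle $\gamma$ on $X_E$ with $2d_b(\gamma)=m_c(\alpha)$. Thus $X_E$ carries a cycle of odd degree and of codimension $b$ in $\PP^{n-1}$. Let $L/E$ be any extension. Intersecting this cycle with linear spaces and using Springer's theorem, we see that $q_L$ is isotropic on every subspace of dimension $b+1$.

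Take $L=E(t_1,\dots,t_w)$, with the $t_j$ indeterminates. The form $q_L$ restricts on some subspace to $\langle t_1,\dots,t_w\rangle\perp q'_L$. This form is anisotropic of dimension $n-w$. Hence $n-w\leq b$, that is, $N\leq c-i$.
\end{proof}

\begin{proposition}
\label{prop:witt}
Let $q$ be an anisotropic form of type $(r,s)$ with $r\geq1$, and of dimension $n$. Let $i=\iu(q)$, and let $2^v$ be the largest power of two dividing $n-i$. If $q_E$ is nondefective, then its Witt index is not congruent to any of $1,\dots,i-1$ modulo $2^v$.
\end{proposition}
\begin{proof}
We may assume that $i\geq2$. By (Q4) we have $i\leq2^v$. By (Q1) and (Q2), the form $q_{F(q)}$ is nondefective, of Witt index $i$. Let $X$ be the quadric of $q$, and $X_1$ the quadric of $(q_{F(q)})_{\an}$.

Let $\alpha$ be the class of the closure in $X\times X$ of a linear subspace $\PP^{i-1}$ of the generic fiber of the first projection. That projection sends $h_2^{i-1}\cap\alpha$ to $[X]$, which has degree two. Putting $c_0=n-i$, we get
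\[
m_{c_0}(\alpha)=d_{1,\,n-i}(\alpha)=2.
\]

Consider the chain of $c_0$. We claim that $m_{c_t}(\beta)\equiv m_{c_{t+1}}(\beta^\top)\pmod4$ for all $t<z$ and all $\beta\in\CH(X\times X)$. For even $t$ this is Lemma~\ref{lemm:chain} for $X$, with $\delta=i$. For odd $t$ we have
\[
c_{t+1}<c_t\leq c_0-2^{v+1}\leq(c_0-i)-i.
\]
Lemma~\ref{lemm:reduction} then allows us to replace $X$ by $X_1$, to which Lemma~\ref{lemm:chain} applies with $\delta=-i$. This proves the claim. After replacing $\alpha$ by its transpose if necessary, we therefore have
\begin{equation}
\label{eq:bottom}
m_{2^v}(\alpha)\equiv2\pmod4.
\end{equation}

Suppose now that $q_E$ is nondefective, of Witt index $w=2^vx+j$ with $0<j<i$. Let $N=n-2w$, and let $X'$ be the quadric of $(q_E)_{\an}$. The integer $c=c_0-2^{v+1}x$ is an odd multiple of $2^v$, and
\[
\delta=N-c=i-2j
\]
satisfies $|\delta|<i$. In particular $c>-i\geq-2^v$, so that $c$ is positive. By \eqref{eq:bottom} and Lemma~\ref{lemm:gap} we have $c\neq2^v$. Hence $c\geq3\cdot2^v$, and $N-i>c-2i\geq2^v$.

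By Lemma~\ref{lemm:reduction}, there is a cycle $\alpha'$ on $X'\times X'$ with $m_{2^v}(\alpha')\equiv2\pmod4$. Since $|\delta|<i$, Lemma~\ref{lemm:chain} applies to $X'$ at every step of the chain of $c$. It follows that one of $m_c(\alpha')$ and $m_c(\alpha'^\top)$ is congruent to $2$ modulo four. But both vanish, because $c>N-i$. This is a contradiction.
\end{proof}

The examples in the next proof are restrictions of generic multiples of a Pfister form. This is the usual construction showing that Hoffmann's bound is attained.

\begin{theorem}
\label{th:values}
Let $r\geq1$, $s\geq0$, $i\geq1$ be integers, and $n=2r+s$. The following conditions are equivalent.
\begin{enumerate}[(i)]
\item Over some field of characteristic two, there is an anisotropic form $q$ of type $(r,s)$ with $\iu(q)=i$.
\item There is a power $2^v\geq i$ which divides $n-i$, and modulo which $r$ is not congruent to any of $1,\dots,i-1$.
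\end{enumerate}
\end{theorem}
\begin{proof}
Assume (i), and let $2^v$ be the largest power of two dividing $n-i$. We have $2^v\geq i$ by (Q4). Over a separable closure, $q$ is nondefective of Witt index $r$. So (ii) follows from Proposition~\ref{prop:witt}.\\

Assume (ii). The case $n=2$ is clear, so let $n\geq3$. Put $e=2^v-i$. By assumption, $r=2^vg-e_1$ with $g\geq1$ and $0\leq e_1\leq e$. The integer
\[
n+e-2^{v+1}g=s+e-2e_1
\]
is divisible by $2^v$ and greater than $-2^v$. We write it as $2^vf$, with $f\geq0$.

Let $F$ be the field of rational functions over $\Ft$ in variables $a_1,\dots,a_g$, $t_1,\dots,t_v$, $x_1,\dots,x_g$ and $y_1,\dots,y_f$. Let $\pi$ be the bilinear Pfister form $\langle\!\langle t_1,\dots,t_v\rangle\!\rangle$, and put
\[
\psi=\pi\otimes\big(x_1[1,a_1]\perp\cdots\perp x_g[1,a_g]\perp\langle y_1,\dots,y_f\rangle\big).
\]
This form has type $(2^vg,2^vf)$ and dimension $n+e$. It is a sum of anisotropic forms over $\Ft(a_1,\dots,a_g)$, multiplied by monomials in the other variables which are distinct modulo squares. Hence it is anisotropic. For the same reason, its isotropy index is exactly $2^v$ over the quadratic extension splitting $[1,a_1]$. So $\iu(\psi)\leq2^v$ by (Q3).

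We check that equality holds. Decompose an isotropic vector of $\psi_{F(\psi)}$ along the blocks $x_j\pi\otimes[1,a_j]$ and $\pi\otimes\langle y_j\rangle$. The blocks of the second kind stay anisotropic over $F(\psi)$, by (Q1) and (Q2). If a block of the first kind becomes isotropic, it becomes hyperbolic, and $\iu(\psi)\geq2^v$. Otherwise the nonzero components of the vector have nonzero values $\lambda_j$, with $\sum\lambda_j=0$. Pfister forms are round (\cite[\S\S6, 9]{EKM}), so each corresponding block contains a subspace isometric to $\pi\otimes\langle\lambda_j\rangle$. The diagonal in the sum of these subspaces is totally isotropic of dimension $2^v$. Thus $\iu(\psi)=2^v$, and $\dim\psi-\iu(\psi)=n-i$.

Now replace $e_1$ of the binary summands $[\lambda,\mu]$ of $\psi$ by $\langle\lambda\rangle$, and then delete $e-e_1$ of the one-dimensional summands. This is possible because $2^vf+e_1-(e-e_1)=s\geq0$. We obtain an anisotropic form $q$ of type $(r,s)$, which is the restriction of $\psi$ to a subspace of codimension $e$. Applying (Q3) to $\psi_{F(q)}$, we get $\iu(q)\geq2^v-e=i$.

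The form $q_{F(\psi)}$ is isotropic since $e<2^v$, and it is nondefective. Hence $F(\psi)(q)/F(\psi)$ is purely transcendental by (Q2). Suppose that $\iu(q)>i$. The restriction of $q$ to a subspace of dimension $n-i$ is then isotropic over $F(q)$, hence over $F(\psi)(q)$, and hence over $F(\psi)$. This contradicts (Q5). Therefore $\iu(q)=i$.
\end{proof}

\begin{remark}
For $r=0$ the condition on $r$ is empty. The remaining condition, together with $i<n$, is Scully's description of the first isotropy indices of quasilinear forms \cite{Scu}. So the possible values of $\iu$ are now known for every type.

For instance, when $n$ is a power of two and $r\geq1$, they are exactly the powers of two dividing $r$. In dimension $16$, Hoffmann's bound allows the values $1,2,4,8$. Yet every anisotropic form of type $(7,2)$, $(5,6)$ or $(3,10)$ has first isotropy index one.
\end{remark}

\begin{thebibliography}{MVW06}

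\bibitem[AE25]{AE}
T.~Annala and E.~Elmanto.
\newblock Motivic Steenrod operations at the characteristic via infinite ramification.
\newblock arXiv:2506.05585, 2025.

\bibitem[DI07]{DI}
D.~Dugger and D.~Isaksen.
\newblock The Hopf condition for bilinear forms over arbitrary fields.
\newblock {\em Ann. of Math. (2)}, 165, 2007.

\bibitem[EKM08]{EKM}
R.~Elman, N.~Karpenko, and A.~Merkurjev.
\newblock {\em The algebraic and geometric theory of quadratic forms}.
\newblock Amer. Math. Soc. Colloq. Publ. 56, 2008.

\bibitem[Hau13]{Hau}
O.~Haution.
\newblock On the first Steenrod square for Chow groups.
\newblock {\em Amer. J. Math.}, 135, 2013.

\bibitem[HK{\O}17]{HKO}
M.~Hoyois, S.~Kelly, and P.~A. {\O}stv{\ae}r.
\newblock The motivic Steenrod algebra in positive characteristic.
\newblock {\em J. Eur. Math. Soc.}, 19, 2017.

\bibitem[Kar03]{Kar03}
N.~Karpenko.
\newblock On the first Witt index of quadratic forms.
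\newblock {\em Invent. Math.}, 153, 2003.

\bibitem[Kar22]{Kar22}
N.~Karpenko.
\newblock An ultimate proof of Hoffmann--Totaro's conjecture, 2022.

\bibitem[KM03]{KM}
N.~Karpenko and A.~Merkurjev.
\newblock Essential dimension of quadrics.
\newblock {\em Invent. Math.}, 153, 2003.

\bibitem[Mer03]{Mer}
A.~Merkurjev.
\newblock Steenrod operations and degree formulas.
\newblock {\em J. Reine Angew. Math.}, 565, 2003.

\bibitem[Mil58]{Mil}
J.~Milnor.
\newblock The Steenrod algebra and its dual.
\newblock {\em Ann. of Math. (2)}, 67, 1958.

\bibitem[MVW06]{MVW}
C.~Mazza, V.~Voevodsky, and C.~Weibel.
\newblock {\em Lecture notes on motivic cohomology}.
\newblock Clay Math. Monogr. 2, 2006.

\bibitem[Pri20]{Pri}
E.~Primozic.
\newblock Motivic Steenrod operations in characteristic $p$.
\newblock {\em Forum Math. Sigma}, 8, 2020.

\bibitem[Scu16]{Scu}
S.~Scully.
\newblock Hoffmann's conjecture for totally singular forms of prime degree.
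\newblock {\em Algebra Number Theory}, 10, 2016.

\bibitem[SZ25]{SZ}
S.~Scully and G.~Zhu.
\newblock Rationality of cycles modulo 2 on products of generically smooth quadrics in characteristic 2.
\newblock arXiv:2510.22502, 2025.

\bibitem[Tot08]{Tot}
B.~Totaro.
\newblock Birational geometry of quadrics in characteristic 2.
\newblock {\em J. Algebraic Geom.}, 17, 2008.

\bibitem[Vis11]{Vis}
A.~Vishik.
\newblock Excellent connections in the motives of quadrics.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 44, 2011.

\bibitem[Voe03]{Voe}
V.~Voevodsky.
\newblock Reduced power operations in motivic cohomology.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 98, 2003.

\end{thebibliography}

\end{document}
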